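\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\Li{\operatorname{Li}}
\def\lcm{\operatorname{lcm}}
\def\dd{\textup{d}}

\begin{document}

\title[$p$-adic zeta functions and $G$-functions]{$p$-adic zeta functions and $G$-functions\\ at almost all rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a prime $p$ and integers $s,L$. We prove that the $p$-adic Hurwitz zeta values $\zeta_p(2,a/q),\dots,\zeta_p(s,a/q)$ satisfy no algebraic relation of degree at most $L$ over $\Q$, for all but $O(q^{1-\delta})$ residues $a$ modulo $q$. In particular, together with $1$ they are linearly independent. Each of them is irrational for all but $O(\log^2q)$ residues. The only condition on $q$ is that it be divisible by $p$ (by $4$ if $p=2$). We also prove that linearly independent $G$-functions take linearly independent $p$-adic values at almost all rational points of a disc of convergence, and that $p$-adic logarithms and polylogarithms at almost all tuples of rational points satisfy no relation of a given degree. Earlier independence criteria for these values apply to sets of arguments of density zero.

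\medskip\noindent
{\sc R\'esum\'e.} Nous montrons que les valeurs de la fonction z\^eta de Hurwitz $p$-adique en $a/q$ ne v\'erifient aucune relation alg\'ebrique de degr\'e donn\'e, sauf pour $O(q^{1-\delta})$ classes $a$ modulo $q$, et que chacune est irrationnelle, sauf pour $O(\log^2q)$ classes. Nous obtenons aussi l'ind\'ependance lin\'eaire des valeurs $p$-adiques de $G$-fonctions en presque tout point rationnel.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and plan of the article}

Krattenthaler and Rivoal \cite{KR} studied the denominators of hypergeometric linear forms in order to approach the irrationality, and ultimately the independence, of zeta values. At the real place, a solution of this problem has now been announced (see \S\ref{ss:real}). At a finite place it is wide open. There, hypergeometric constructions prove that given values are independent only when the argument is $p$-adically very large or very small compared with its height. A typical rational number is neither.

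In this article we treat typical rational arguments. We show that the expected independence holds, in every fixed degree, outside a set whose density decays like a power of the height. This applies to $p$-adic Hurwitz zeta values of all weights, to $p$-adic logarithms and polylogarithms, and to the $p$-adic values of arbitrary $G$-functions. No bound is assumed on the coefficients of a hypothetical relation, and the relation may change from one point to the next.

The results have two limits. They count the exceptional points without locating them, so they do not decide the nature of any named number, such as the Kubota--Leopoldt value $\zeta_p(3)$. And the degree of the relations must be bounded in terms of the height, so they do not give transcendence.

Section~\ref{s:back} reviews earlier work. The theorems are stated in Section~\ref{s:results}, and their consequences are drawn in Section~\ref{s:cons}. Section~\ref{s:idea} explains the idea of the proofs. Their common core is the construction of Section~\ref{s:aux}. Sections~\ref{s:arith} and \ref{s:zero} contain the arithmetic lemmas and the zero lemmas, and the theorems are proved in Sections~\ref{s:hur} and \ref{s:G}. Section~\ref{s:persp} lists open questions.

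Throughout, $p$ is a fixed prime and $\dd_n=\lcm(1,\dots,n)=e^{n+o(n)}$.

\section{Background}\label{s:back}

\subsection{The real place}\label{ss:real}
After Ap\'ery's theorem on $\zeta(3)$, Ball and Rivoal \cite{BR} proved that $\zeta(3),\zeta(5),\dots,\zeta(s)$ span a space of dimension $\gg\log s$. Fischler \cite{Fi} raised this to $\sqrt{s/\log s}$ by using Siegel's lemma in place of explicit series. In September 2026 Fauzan proved that $\zeta(5)$ is irrational; see \cite{FLSZ}. For real Hurwitz values of a fixed weight and large denominator $q$, Li \cite{Li} proved that more than $\varphi(q)/(20\log q)$ are irrational.

In December 2026, proofs were announced of the algebraic independence of the odd zeta values \cite{OA} and of the period conjecture for mixed Tate motives \cite{Go}. We know these preprints through their use in \cite{Xi}, and nothing below depends on them. They concern complex periods, and we know of no consequence for the $p$-adic numbers studied here.

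\subsection{$p$-adic zeta values}\label{ss:padic}
Let $B_j$ be the Bernoulli numbers, with $B_1=-\frac12$. For $x\in\Q_p$ with $|x|_p>1$, put
\begin{equation}\label{eq:Z}
Z_1(x)=-\log_px+\sum_{j\ge1}\frac{(-1)^jB_j}{j\,x^j},\qquad
Z_k(x)=\frac1{k-1}\sum_{j\ge0}\binom{1-k}{j}B_j\,x^{1-k-j}\quad(k\ge2).
\end{equation}
The series converge because $|B_j|_p\le p$. They are the Volkenborn integrals of $-\log_p(x+t)$ and $(x+t)^{1-k}/(k-1)$ over $t\in\Z_p$, and therefore
\begin{equation}\label{eq:diff}
Z_k(x)-Z_k(x+1)=x^{-k}\qquad(k\ge1).
\end{equation}
The function $-Z_1$ is Diamond's digamma function. For $k\ge2$ (and $|x|_2\ge4$ if $p=2$), the $p$-adic Hurwitz zeta value is $\zeta_p(k,x)=\omega(x)^{k-1}Z_k(x)$, where $\omega(x)$ is a power of $p$ times a root of unity of $\Q_p$. The Kubota--Leopoldt $L$-values are linear combinations of the $Z_k(a/q)$. For all this see \cite[Chapter 11]{Co}.

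Calegari \cite{Ca} proved the irrationality of $\zeta_2(3)$ and $\zeta_3(3)$, and Sprang \cite{Sp} proved a $p$-adic analogue of the Ball--Rivoal theorem. Irrationality and linear independence criteria for given Hurwitz values are due to Beukers \cite{Be}, Bel \cite{Bel}, and Kawashima and Po\"els \cite{KP}. They require $|x|_p$ to be large compared with the denominator of $x$.

\subsection{$p$-adic values of $G$-functions}\label{ss:G}
A $G$-function is here a series $\sum a_nz^n\in\Q[[z]]$ that satisfies a linear differential equation over $\Q(z)$ and for which $|a_n|$ and the common denominator of $a_0,\dots,a_n$ are $e^{O(n)}$. These series form a ring stable under differentiation. Examples are the polylogarithms $\Li_k(z)=\sum_{n\ge1}z^n/n^k$ and the hypergeometric series ${}_{m+1}F_m$ with rational parameters.

The independence theorems for their $p$-adic values (see \cite{Bo,An}) require $|z|_p$ to be small compared with the height of $z$. For $p$-adic logarithms, linear independence is known in general \cite{Br}, but the general question of relations of higher degree is open.

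\subsection{Counting exceptional points}\label{ss:count}
Schneider's method, and the determinant method of Bombieri and Pila \cite{BP}, bound the number of rational points on a transcendental curve. Masser \cite{Ma} did this for the graph of $\zeta$. In these results both coordinates have bounded height. Here only the argument has.

We borrow several ideas. Grouping points into $p$-adic discs comes from Heath-Brown \cite{HB}. The use of Siegel's lemma for zeta values comes from \cite{Fi}. Turning a linear dependence into a good simultaneous approximation is classical, and is used in this subject in \cite{Li}. The zero lemmas follow Shidlovskii \cite{Sh}, and Lemma~\ref{l:one} is of a type familiar from the work of Ostrowski and of Karr \cite{Ka}.

\section{The main results}\label{s:results}

We say that numbers $\xi_1,\dots,\xi_g\in\Q_p$ \emph{satisfy a relation of degree at most $L$} if a nonzero polynomial in $\Q[X_1,\dots,X_g]$ of total degree at most $L$ vanishes at $(\xi_1,\dots,\xi_g)$. For $L=1$ this means that $1,\xi_1,\dots,\xi_g$ are linearly dependent over $\Q$.

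Let $q\ge3$ be a multiple of $p$, and let $c_1,\dots,c_r$ be integers that are pairwise incongruent modulo $q$. A residue $a$ modulo $q$ is \emph{admissible} if $p$ divides none of the $a+c_i$. We consider the $rs$ numbers
\begin{equation}\label{eq:family}
Z_k\Big(\frac{a+c_i}{q}\Big),\qquad 1\le k\le s,\quad 1\le i\le r.
\end{equation}
By \eqref{eq:diff}, changing $a$ or $c_i$ modulo $q$ only adds rational numbers to them.

\begin{Theorem}\label{t:1}
Let $r,s,L\ge1$ and $M=\binom{rs+L}{L}$. The number of admissible residues $a$ modulo $q$ for which the numbers \eqref{eq:family} satisfy a relation of degree at most $L$ is at most
\[
20\,p^2rsLM\;q^{1-1/(4M^3)}.
\]
\end{Theorem}

For weaker conclusions there are far fewer exceptions.

\begin{Theorem}\label{t:2}
{\em i)} Let $k,D\ge1$. The number of residues $a$ modulo $q$, prime to $p$, for which $Z_k(a/q)$ is algebraic of degree at most $D$ is at most $4000\,p^2kD^4(\log q)^2$.

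{\em ii)} For all but $O\big((\log q)^{rs+1}\big)$ admissible residues $a$, the numbers \eqref{eq:family} and $1$ span a $\Q$-vector space of dimension at least $1+rs/2$. The implied constant depends only on $p,r,s$.
\end{Theorem}

We turn to $G$-functions. Each of them converges on some disc $|z|_p\le p^{-\nu}$, and all values below are $p$-adic sums of the series.

\begin{Theorem}\label{t:3}
Let $f_1,\dots,f_m$ be $G$-functions that are linearly independent over $\Q(z)$ and converge for $|z|_p\le p^{-\nu}$, where $\nu\ge0$ is an integer. Let $M$ be the dimension of the $\Q(z)$-vector space spanned by these functions and all their derivatives. Let $1\le b\le Q$ with $p\nmid b$. Then
\[
f_1(a/b),\ \dots,\ f_m(a/b)
\]
are linearly independent over $\Q$ for all but $O\big(Q^{1-1/(4M^3)}\big)$ multiples $a$ of $p^\nu$ in $[1,Q]$. The implied constant is independent of $b$ and $Q$.
\end{Theorem}

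For polylogarithms we can take several points at once.

\begin{Theorem}\label{t:4}
Let $r,s,L\ge1$ and $M=\binom{rs+L}{L}$. Let $1\le b\le Q$ with $p\nmid b$, and let $c_1,\dots,c_r$ be distinct multiples of $p$ in $[0,Q)$. For all but $O\big(Q^{1-1/(4M^3)}\big)$ multiples $a$ of $p$ in $[1,Q]$, the numbers
\[
\Li_k\Big(\frac{a+c_i}{b}\Big),\qquad 1\le k\le s,\quad 1\le i\le r,
\]
satisfy no relation of degree at most $L$. The implied constant depends only on $p,r,s,L$.
\end{Theorem}

\section{Diophantine consequences}\label{s:cons}

In this section $\delta>0$ depends only on $p$ and on the data that are said to be fixed. Number fields are taken inside $\C_p$.

\begin{Corollary}\label{c:1}
Fix $r,s,L,D$. Let $q$ be a multiple of $p$, and of $4$ if $p=2$. For all but $O(q^{r-\delta})$ tuples $(a_1,\dots,a_r)$ of integers in $[1,q]$ prime to $p$, the numbers $\zeta_p(k,a_i/q)$, where $2\le k\le s$ and $1\le i\le r$, satisfy no polynomial relation of degree at most $L$ over any number field of degree at most $D$.
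\end{Corollary}

\begin{proof}
Such a relation gives one among the $Z_k(a_i/q)$ over a field of degree at most $pD$. Its norm is a relation over $\Q$ of degree at most $pDL$. Only $O(q^{r-1})$ tuples have a repeated entry. For the others, fix the differences $c_i=a_i-a_1$ modulo $q$ and apply Theorem~\ref{t:1}.
\end{proof}

Since $\varphi(q)\gg q/\log\log q$, the conclusion holds for almost all reduced fractions with denominator $q$. The explicit constants also allow the parameters to grow with $q$.

\begin{Corollary}\label{c:2}
Fix $k\ge1$, and let $q\to\infty$ through the multiples of $p$. For all but $o(\varphi(q))$ units $a$ modulo $q$, both of the following hold.

{\em i)} The numbers $1$ and $Z_j(a/q)$, $1\le j\le(\log q)^{1/4}$, are linearly independent over $\Q$.

{\em ii)} The number $Z_k(a/q)$ is either transcendental or of degree greater than $q^{1/4}/\log q$.
\end{Corollary}

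\begin{proof}
Take $r=L=1$ and $s=\lfloor(\log q)^{1/4}\rfloor$ in Theorem~\ref{t:1}, and $D=\lfloor q^{1/4}/\log q\rfloor$ in Theorem~\ref{t:2}.
\end{proof}

\begin{Corollary}\label{c:3}
Fix $r,s,L$, and let $b\le Q$ be a positive integer prime to $p$. For all but $O(Q^{r-\delta})$ tuples $(a_1,\dots,a_r)$ of multiples of $p$ in $[1,Q]$, the numbers $\Li_k(a_i/b)$, where $1\le k\le s$ and $1\le i\le r$, satisfy no relation of degree at most $L$. This holds in particular for the logarithms $\log_p(1-a_i/b)$.
\end{Corollary}

\begin{proof}
Discard the tuples with a repeated entry. By symmetry we may assume that $a_1$ is the smallest entry. Apply Theorem~\ref{t:4} for each choice of the differences $c_i=a_i-a_1$.
\end{proof}

\begin{Corollary}\label{c:4}
Fix $D$ and a $G$-function $f$ that is transcendental over $\Q(z)$ and converges for $|z|_p\le p^{-\nu}$. Among the $\asymp Q^2$ rational points $z$ of height at most $Q$ in this disc, there are only $O(Q^{2-\delta})$ at which $f(z)$ is algebraic of degree at most $D$.
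\end{Corollary}

\begin{proof}
Apply Theorem~\ref{t:3} to the powers $1,f,\dots,f^D$ of $f(z)$ and of $f(-z)$, and sum over~$b$.
\end{proof}

\section{The principle of the proofs}\label{s:idea}

Suppose that there are many exceptional points. Then many of them lie in a single progression whose modulus is essentially a large power $P$ of $p$. Let $y$ be the index along this progression. Our $M$ functions become power series $g_\alpha$ in $Py$, so they are almost constant on $\Z_p$.

We form $F=\sum_\alpha A_\alpha(y)g_\alpha(y)$ with polynomials $A_\alpha$ of degree less than $K$, and require $F\equiv0$ modulo $P^T$. This amounts to $K$ congruences modulo $P^T$, and a tail that is negligible when $T$ is small compared with $K$. There are $MK$ unknowns, so a solution exists with coefficients of size about $P^{T/M}$. That is the size that Dirichlet's theorem gives for $M$ arbitrary numbers. The difference is that one solution now serves for every $y$ at once.

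At an exceptional point the values span a space of dimension $d<M$. They then have rational approximations that are too good for linear forms of this quality. Replacing the values by these approximations turns $F(y)$ into exactly $0$. The functional equation provides $n$ such equations for each exceptional point, and a zero lemma allows only about $MK$ of them in all.

The margin in this argument is a small multiple of $K\log P$, and it has to cover the arithmetic cost of evaluating $F$. For this it is essential that the $A_\alpha$ be polynomials in the index $y$, and not in the argument $a/q$ or $a/b$. Finally, $n$ tends to infinity with all other data fixed. This is why the size of the hypothetical relations plays no role.

\section{An auxiliary function}\label{s:aux}

Let $(\beta_l)_{l\ge0}$ be one of the two sequences
\[
\beta_l(y)=y^l\qquad\text{or}\qquad\beta_l(y)=\binom yl.
\]
Let $\mathcal B$ be the space of series $f=\sum_lf_l\beta_l$ with $f_l\in\Q_p$ tending to $0$, with norm $\max_l|f_l|_p$. In the first case $\mathcal B$ is the algebra of analytic functions on the closed unit disc. In the second it is the algebra of continuous functions on $\Z_p$. In both cases
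\begin{equation}\label{eq:basis}
y^i\beta_l\in\Z\beta_0+\dots+\Z\beta_{l+i}.
\end{equation}
For a power $P\ge p$ of $p$ and integers $1\le d<M$, put
\[
\gamma(M,d,P)=\frac{(M-d)^2}{2Md^2}\,\log P.
\]

\begin{Proposition}\label{p:aux}
Let $g_1,\dots,g_M$ be power series in $Py$ with bounded coefficients in $\Q_p$. Let $\Gamma_1,\dots,\Gamma_R$ be finitely generated subgroups of $\Q_p$ of rank at most $d$. For each $i$, fix a nonzero element $\theta_i\in\Gamma_i$ and a norm $\|\cdot\|$ on $\Gamma_i\otimes\mathbb R$. Let $\eta<\gamma(M,d,P)$.

For every large integer $K$ there exist $A_1,\dots,A_M\in\Z\beta_0+\dots+\Z\beta_{K-1}$, not all zero, and $\Q$-linear maps $\phi_i\colon\Q\Gamma_i\to\Q$ with the following properties.

{\em a)} We have $\phi_i(\theta_i)=1$. For each fixed $\xi\in\Gamma_i$, the number $\phi_i(\xi)$ tends $p$-adically to $\xi/\theta_i$ as $K\to\infty$.

{\em b)} Put $F=\sum_\alpha A_\alpha g_\alpha$. Let $\lambda\colon\mathcal B\to\Q_p$ be a linear form of norm at most $1$ such that
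\[
\lambda(\beta_lg_\alpha)\in\Gamma_i\quad\text{and}\quad\|\lambda(\beta_lg_\alpha)\|\le e^{\eta K}\qquad(0\le l<K,\ 1\le\alpha\le M).
\]
Then $\phi_i(\lambda(F))=0$.
\end{Proposition}

\begin{proof}
Put $T=\lfloor K(M-d)/d\rfloor$. The implied constants below do not depend on $K$ or $\lambda$.

\emph{The polynomials.} Choose an integer $c\ne0$ such that all the $cg_\alpha$ lie in $\Z_p[[Py]]$. Write $cF=\sum_lf_l\beta_l$. By \eqref{eq:basis}, we have $f_l\in P^{\max(0,\,l-K+1)}\Z_p$ for every choice of the $A_\alpha$. So the sequence $(f_l)$ takes at most $P^{KT+T^2/2}$ values modulo $P^T$. It depends additively on the $MK$ integer coefficients of the $A_\alpha$. By the box principle there is a nonzero choice of these coefficients, of absolute value at most
\[
H=P^{(KT+T^2/2)/(MK)},
\]
for which all the $f_l$ lie in $P^T\Z_p$. Then $F$ has norm $O(P^{-T})$.

\emph{The linear maps.} Fix $i$ and drop it from the notation. Choose a basis $\vartheta_1=1,\vartheta_2,\dots,\vartheta_t$ of $\theta^{-1}\Q\Gamma$ consisting of elements of $\Z_p$. Thus $t\le d$. Choose an integer $c'\ge1$ with $c'\theta^{-1}\Gamma\subset\bigoplus_j\Z\vartheta_j$. The congruences
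\[
x_j\equiv x_1\vartheta_j\pmod{P^T}\qquad(2\le j\le t)
\]
define a sublattice of $\Z^t$ of index $P^{T(t-1)}$. By Minkowski's theorem it contains a nonzero vector with $\max_j|x_j|\le P^{T(1-1/d)}$. Here $x_1\ne0$, for otherwise every $x_j$ would be a multiple of $P^T$, hence zero.

Define $\phi(\theta\vartheta_j)=x_j/x_1$. For $\xi\in\Gamma$, write $c'\xi/\theta=\sum_jn_j\vartheta_j$ with $n_j\in\Z$. Then
\[
N(\xi):=c'x_1\phi(\xi)=\sum_jn_jx_j
\]
is an integer, and
\begin{equation}\label{eq:N}
N(\xi)\equiv c'x_1\xi/\theta\pmod{P^T\Z_p},\qquad |N(\xi)|\ll\|\xi\|\,P^{T(1-1/d)}.
\end{equation}
Since $|x_1|_p\ge1/|x_1|$, the congruence gives $|\phi(\xi)-\xi/\theta|_p\ll P^{-T/d}$. This proves a).

\emph{The product formula.} Take $\xi=\lambda(F)$. Then $\xi\in\Gamma$, $\|\xi\|\le MKHe^{\eta K}$ and $|\xi|_p\ll P^{-T}$. By \eqref{eq:N},
\[
|N(\xi)|\,|N(\xi)|_p\ll K\exp\Big(\eta K-T\Big(\frac1d-\frac1M-\frac{T}{2KM}\Big)\log P\Big)
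=e^{(\eta-\gamma(M,d,P)+o(1))K}.
\]
For large $K$ the left side is less than $1$. So the integer $N(\xi)$ is zero, which proves b).
\end{proof}

\section{Arithmetic lemmas}\label{s:arith}

The first lemma controls the denominators that arise from iterating \eqref{eq:diff}.

\begin{Lemma}\label{l:lcm}
If $1\le u\le2q$ and $J\ge1$, then
\[
\lcm\big(u,\,u+q,\,\dots,\,u+(J-1)q\big)\le(J+1)\,\dd_J\,q^{2J}.
\]
\end{Lemma}

\begin{proof}
Dividing by $\gcd(u,q)$, we may assume that $u$ and $q$ are coprime. Let $\Pi$ be the product of the $J$ terms, so that $\Pi\le q^J(J+1)!$. A prime dividing $q$ divides no term. Let $\ell\nmid q$ be a prime, and let $\ell^h$ be its highest power dividing one of the terms. Each power $\ell^j$ divides at least $\lfloor J/\ell^j\rfloor$ terms, and at least one term if $j\le h$. Hence $v_\ell(\Pi)\ge v_\ell(J!)+h-v_\ell(\dd_J)$. The least common multiple is therefore at most
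\[
\dd_J\,\frac{\Pi}{J!}\prod_{\ell\mid q}\ell^{\,v_\ell(J!)}\le\dd_J\,(J+1)\,q^J\cdot q^J.\qedhere
\]
\end{proof}

Consider now a system $g'=\Omega g$, where $\Omega$ is a square matrix over $\Q(y)$. Define matrices $\Omega_j$ by
\begin{equation}\label{eq:rec}
\Omega_0=\mathrm{Id},\qquad(j+1)\Omega_{j+1}=\Omega_j'+\Omega_j\Omega,
\end{equation}
so that $g^{(j)}/j!=\Omega_jg$ for every solution $g$. Let $y_0\in\Q$ be an ordinary point, that is, not a pole of $\Omega$. We say that the system has \emph{size at most $S$ at $y_0$} if, for each $n$, there is an integer $\Lambda\ge1$ such that the matrices $\Lambda\Omega_j(y_0)$, $0\le j<n$, have integer entries of absolute value at most $e^{Sn+o(n)}$.

In the next two lemmas, $Q\ge3$, the integers $b$ and $h$ lie in $[1,Q]$, and $a_0,y_0$ are integers with $1\le a_0+hy_0\le Q$.

\begin{Lemma}\label{l:G}
Let $f$ be a vector of $G$-functions, linearly independent over $\Q(z)$, that satisfies a first order linear system over $\Q(z)$. Then the system satisfied by $f\big((a_0+hy)/b\big)$ has size $O(\log Q)$ at $y_0$, provided that $y_0$ is an ordinary point. The implied constant depends only on $f$.
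\end{Lemma}

\begin{proof}
Form the matrices $\Omega_j(z)$ for the system in the variable $z$. Let $V\in\Z[z]$ vanish only at the poles of $\Omega$ and be such that $V\Omega$ has entries in $\Z[z]$. By \eqref{eq:rec}, the entries of $V^j\Omega_j$ are polynomials of degree $O(j)$ with coefficients of absolute value $e^{O(j)}$.

A theorem of D.~V.~and G.~V.~Chudnovsky states that, under our hypothesis on $f$, the coefficients of all the $V^j\Omega_j$ with $j\le n$ have a common denominator $e^{O(n)}$ (\cite{CC}; see also \cite[Chapter VI]{An}). Now evaluate at $z=(a_0+hy_0)/b$ and multiply by $(h/b)^jV(z)^{-j}$. The resulting matrices have entries and common denominator bounded by $Q^{O(n)}$.
\end{proof}

\begin{Lemma}\label{l:poly}
Let $c_1,\dots,c_r$ be integers in $[0,Q)$, and put $z_i=(a_0+c_i+hy)/b$. Suppose that no $z_i$ equals $1$ at $y=y_0$. The monomials of degree at most $L$ in the functions $\Li_k(z_i)$, $1\le k\le s$, satisfy a system that has size at most $(4r+sL+1)\log Q$ at $y_0$.
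\end{Lemma}

\begin{proof}
Put $u_i=a_0+c_i+hy_0$ and $w_i=b-u_i$. These are nonzero integers of absolute value at most $2Q$. In the variable $\tau=h(y-y_0)$, the functions $\ell_k=\Li_k(z_i)$ satisfy
\[
\ell_1'=\frac1{w_i-\tau},\qquad\ell_k'=\frac{\ell_{k-1}}{u_i+\tau}\quad(k\ge2).
\]
The system for the monomials is the one induced by these equations. Treat the initial values $\ell_k(0)$ as indeterminates. By induction on $k$, the coefficient of $\tau^j$ in $\ell_k$, for $j<n$, is a linear form in $1,\ell_1(0),\dots,\ell_k(0)$ whose coefficients lie in $(u_iw_i)^{-j}\dd_n^{-k}\Z$ and have absolute value at most $1$. So $\Lambda=\dd_n^{sL}\prod_i|u_iw_i|^n$ is a common denominator for the monomials, whose coefficients have absolute value $e^{o(n)}$. Returning to the variable $y$ multiplies them by $h^j\le Q^n$.
\end{proof}

\section{Zero lemmas}\label{s:zero}

Let $\mathbb F$ be a field of characteristic $0$. Fix integers $a_0$ and $h\ge1$, and put $m_i=a_0+c_i+hy$. We work in the polynomial ring $\mathbb F(y)[X]$ in variables $X_{k,i}$, where $1\le i\le r$. We equip it with one of two operators.

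In the \emph{difference case}, the $c_i$ are pairwise incongruent modulo $q$, and $k$ runs through a finite set of positive integers. The operator is the $\mathbb F$-algebra automorphism $\sigma$ given by
\[
\sigma y=y+q,\qquad\sigma X_{k,i}=X_{k,i}-u_{k,i},\qquad u_{k,i}=\sum_{0\le l<h}\frac1{(m_i+lq)^k}.
\]

In the \emph{differential case}, the $2r$ numbers $-c_i$ and $b-c_i$ are distinct, and $1\le k\le s$. The operator is the derivation
\[
\partial=\frac{\partial}{\partial y}+\sum_i\frac{h}{b-m_i}\,\frac{\partial}{\partial X_{1,i}}+\sum_i\frac h{m_i}\,D_i,\qquad D_i=\sum_{k=2}^sX_{k-1,i}\,\frac{\partial}{\partial X_{k,i}}.
\]

\begin{Lemma}\label{l:one}
Every nonzero $\mathbb F(y)$-subspace of $\mathbb F(y)[X]$ that is stable under $\sigma$, respectively $\partial$, contains $1$.
\end{Lemma}

\begin{proof}
Give $X_{k,i}$ the weight $k$, and order the monomials by weight, breaking ties arbitrarily. Take a nonzero $\Psi$ in the subspace whose leading monomial is as small as possible, and make it monic. Then $\sigma\Psi-\Psi$, respectively $\partial\Psi$, involves only smaller monomials, so it is zero. It remains to deduce that $\Psi$ does not depend on $X$.

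\emph{Difference case.} Suppose that it does. The operators $\partial/\partial X_{k,i}$ commute with $\sigma$. By differentiating we obtain a $\sigma$-invariant polynomial $e_0+\sum e_{k,i}X_{k,i}$ of degree exactly one. The $e_{k,i}$ are periodic rational functions, hence constants, and
\[
e_0(y+q)-e_0(y)=\sum_{k,i}e_{k,i}u_{k,i}.
\]
Expand both sides in partial fractions in the variable $m=a_0+hy$. For given $k$ and $i$, add the coefficients of $(m-\rho)^{-k}$ over all $\rho\in-c_i+q\Z$. On the left the sum is $0$, and on the right it is $he_{k,i}$. So all the $e_{k,i}$ vanish, a contradiction.

\emph{Differential case.} Write $\Psi=\Psi_w+\Psi_{w-1}+\cdots$ by weight, with $\Psi_w\ne0$. The part of weight $w$ of $\partial\Psi=0$ shows that $\Psi_w$ has constant coefficients. In the part of weight $w-1$, take residues at the $2r$ distinct zeros of the $m_i$ and the $b-m_i$. Since $\partial\Psi_{w-1}/\partial y$ has no residues, we find that $\partial/\partial X_{1,i}$ and $D_i$ annihilate $\Psi_w$. Now $[\partial/\partial X_{k-1,i},D_i]=\partial/\partial X_{k,i}$. So all the $\partial/\partial X_{k,i}$ annihilate $\Psi_w$, and $w=0$.
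\end{proof}

\begin{Lemma}\label{l:diffzero}
In the difference case, let $M$ be the number of monomials of degree at most $L$ in $X$. Let $\Phi\in\Q[y][X]$ be nonzero, of degree at most $L$ in $X$ and less than $K$ in $y$. There are $\Delta,C_0,\dots,C_{M-1}\in\Q[y]$ with
\[
\Delta=\sum_{j<M}C_j\,\sigma^j\Phi,\qquad\Delta\ne0,\qquad\deg\Delta\le MK+O(1).
\]
The implied constant is independent of $\Phi$ and $K$.
\end{Lemma}

\begin{proof}
Let $\mu\le M$ be maximal such that $\Phi,\dots,\sigma^{\mu-1}\Phi$ are linearly independent over $\Q(y)$. Their span is stable under $\sigma$, so it contains $1$ by Lemma~\ref{l:one}. There is a nonzero $U\in\Q[y]$, independent of $\Phi$, such that the coefficients of the $U\sigma^j\Phi$, $j<M$, are polynomials in $y$ of degree at most $K+O(1)$. For $j<\mu$ these coefficients form a $\mu\times M$ matrix of rank $\mu$. Let $\Delta$ be a nonzero minor of order $\mu$. By Cramer's rule, the coefficients that express $1$ in terms of the $U\sigma^j\Phi$ lie in $\Delta^{-1}\Q[y]$.
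\end{proof}

For a general differential system we need a substitute for Lemma~\ref{l:one}. Let $g'=\Omega g$ be a system of rank $M$ over $\Q(y)$, and let $y_0\in\Q$ be an ordinary point. For $v\in\C_p^M$, write $\mathbf v\in\C_p[[y-y_0]]^M$ for the formal solution with initial value $v$. Call $v$ \emph{generic at $y_0$} if the components of $\mathbf v$ are linearly independent over $\C_p(y)$.

\begin{Lemma}\label{l:open}
The generic vectors form an open subset of $\C_p^M$.
\end{Lemma}

\begin{proof}
The differential Galois group $G$ over $\C_p(y)$ acts on the space of formal solutions, which we identify with $\C_p^M$. Under the Galois correspondence, the $G$-stable subspaces are exactly the sets of solutions cut out by differential submodules of the module of row vectors \cite[\S2.4]{PS}. So $v$ is generic if and only if it lies in no proper $G$-stable subspace. This says that $\det(\tau_1v,\dots,\tau_Mv)\ne0$ for some $\tau_1,\dots,\tau_M\in G$, which is an open condition.
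\end{proof}

\begin{Lemma}\label{l:shid}
Let $y_1,\dots,y_R\in\Q$ be distinct ordinary points, and let $v_i$ be generic at $y_i$. Let $A\in\Q[y]^M$ be a nonzero row vector of degree less than $K$. If $A\cdot\mathbf v_i$ vanishes to order at least $n$ at $y_i$ for each $i$, then
\[
R(n-M+1)\le MK+O(1),
\]
where the implied constant depends only on $\Omega$.
\end{Lemma}

\begin{proof}
For a row vector $B$ put $\nabla B=B'+B\Omega$, so that $(B\cdot\mathbf v_i)'=\nabla B\cdot\mathbf v_i$. Let $\mu$ be maximal such that $A,\dots,\nabla^{\mu-1}A$ are linearly independent over $\Q(y)$. Their span contains every $\nabla^tA$. Let $U$ be a fixed polynomial, not vanishing at any ordinary point, that clears the denominators of the $\nabla^jA$ for $j<M$. Let $\Delta$ be a nonzero minor of order $\mu$ of the matrix with rows $U\nabla^jA$, $j<\mu$. Then $\deg\Delta\le MK+O(1)$.

Since $v_i$ is generic, the series $A\cdot\mathbf v_i$ is not zero. So some $B=\nabla^tA$ satisfies $(B\cdot\mathbf v_i)(y_i)\ne0$. By Cramer's rule, $\Delta B=\sum_{j<\mu}C_j\nabla^jA$ with rational functions $C_j$ that are regular at $y_i$. Multiplying by $\mathbf v_i$, we see that $\Delta$ vanishes at $y_i$ to order at least $n-M+1$.
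\end{proof}

\section{Proof of Theorems \ref{t:1} and \ref{t:2}}\label{s:hur}

Both theorems follow from one inequality. We keep the notation of Section~\ref{s:results}, but restrict the weight $k$ in \eqref{eq:family} to a nonempty set $W\subset\{1,\dots,s\}$. Put $M=\binom{r|W|+L}{L}$.

\begin{Proposition}\label{p:hur}
Let $1\le d<M$. Suppose that there are $R\ge1$ admissible residues for which the $M$ monomials of degree at most $L$ in these numbers span a $\Q$-vector space of dimension at most $d$. Then, for every power $P\ge p$ of $p$,
\begin{equation}\label{eq:main}
\frac{(M-d)^2}{2Md^2}\,\log P\;\le\;\log\frac{2eMq}{R}+\frac{6p\,rsLMP\log q}{R}.
\end{equation}
\end{Proposition}

\begin{proof}
Call the $R$ residues exceptional, and suppose that \eqref{eq:main} fails. Choose $\eta$ strictly between its two sides. We may assume that $0\le c_i<q$. Put $z_k(m)=q^{-k}Z_k(m/q)$, so that \eqref{eq:diff} becomes
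\begin{equation}\label{eq:z}
z_k(m+q)=z_k(m)-m^{-k}.
\end{equation}

\emph{Choice of a progression.} Put $h=pP$. The integers $a_0+hy$ with $1\le a_0\le h$ and $0\le y<q$ cover each class modulo $q$ exactly $h$ times. So we can fix $a_0$ and a set $I\subset\{0,\dots,q-1\}$ with $R$ elements such that $a_0+hy_0$ is exceptional for every $y_0\in I$. In particular each $a_0+c_i$ is prime to $p$.

Let $g_1,\dots,g_M$ be the monomials of degree at most $L$ in the functions $z_k(a_0+c_i+hy)$. If $u$ is a $p$-adic unit, then $(1+p\tau/u)^{-j}$ and $\log_p(1+p\tau/u)$ lie in $\Z_p[[\tau]]$. Taking $\tau=Py$ in \eqref{eq:Z}, we see that the $g_\alpha$ are power series in $Py$ with bounded coefficients.

For $y_0\in I$, let $a\in[1,q]$ be congruent to $a_0+hy_0$ modulo $q$. Let $\Gamma_{y_0}$ be the group generated by the monomials of degree at most $L$ in the $z_k(a+c_i)$. It has rank at most $d$, and it contains $\theta_{y_0}=1$.

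\emph{Heights.} Let $n$ tend to infinity with all the preceding data fixed. Put
\[
K=\Big\lfloor\frac{Rn}{2M}\Big\rfloor,\qquad\beta_l(y)=\binom yl.
\]
Consider a point $y=y_0+qj$ with $y_0\in I$ and $0\le j<n$. Then $a_0+hy=a+Jq$ with $0\le J<hn$. By \eqref{eq:z},
\[
z_k(a_0+c_i+hy)=z_k(a+c_i)-\sum_{0\le l<J}\frac1{(a+c_i+lq)^k}.
\]
The sum is $O(\log n)$ in absolute value. Let $\Lambda$ be the product over $i$ of the least common multiples of the integers $a+c_i+lq$, $0\le l<hn$. By Lemma~\ref{l:lcm} and $q\ge3$, we have $\Lambda\le q^{3rhn+o(n)}$.

The linear form $\lambda(f)=\Lambda^{sL}f(y)$ has norm at most $1$. For $l<K$, the number $\lambda(\beta_lg_\alpha)$ is an integer combination of the generators of $\Gamma_{y_0}$. Since $y<qn$ and $K\le qn/2$, the coefficients of this combination are bounded by
\[
\binom{qn}{K}\Lambda^{sL}e^{o(n)}\le\exp\Big(K\log\frac{eqn}{K}+3rsL\,pPn\log q+o(n)\Big).
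\]
The exponent divided by $K$ tends to the right side of \eqref{eq:main}. So $\|\lambda(\beta_lg_\alpha)\|\le e^{\eta K}$ for large $n$, uniformly in $y_0$ and $j$.

\emph{The contradiction.} Proposition~\ref{p:aux} now gives $F=\sum_\alpha A_\alpha g_\alpha$ and maps $\phi_{y_0}$ with $\phi_{y_0}(1)=1$ and
\begin{equation}\label{eq:van}
\phi_{y_0}\big(F(y_0+qj)\big)=0\qquad(y_0\in I,\ 0\le j<n).
\end{equation}
Let $\Phi\in\Q[y][X]$ be the nonzero polynomial obtained from $F$ by writing $X_{k,i}$ in place of $z_k(a_0+c_i+hy)$. By \eqref{eq:z}, the opposite substitution turns $\sigma^t\Phi$ into $F(y+tq)$. So Lemma~\ref{l:diffzero} gives
\[
\Delta(y)=\sum_{t<M}C_t(y)\,F(y+tq)\qquad(y=0,1,2,\dots).
\]
Take $y=y_0+qj$ with $0\le j\le n-M$, and apply $\phi_{y_0}$. The numbers $\Delta(y)$ and $C_t(y)$ are rational, so \eqref{eq:van} gives $\Delta(y)=0$. Therefore
\[
R(n-M+1)\le\deg\Delta\le MK+O(1)\le\frac{Rn}2+O(1),
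\]
which is false for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:1}]
Take $W=\{1,\dots,s\}$ and $d=M-1$, and choose $P$ with $\sqrt q\le P<p\sqrt q$. Put $\delta=1/(4M^3)$ and $C=20p^2rsLM$. The left side of \eqref{eq:main} is at least $\delta\log q$.

Suppose that $R>Cq^{1-\delta}$. Since $\delta\le1/32$, we have $q^{\delta-1/2}\log q\le1$. The right side of \eqref{eq:main} is then less than
\[
\delta\log q+\log\frac{2e}{80}+\frac6{20}<\delta\log q,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:2}]
We first show that, in the situation of Proposition~\ref{p:hur},
\begin{equation}\label{eq:few}
M\ge24\,d^2\log q\quad\Longrightarrow\quad R<6p^2rsLM.
\end{equation}
Take $P=p$. Since $M\ge2d$, the left side of \eqref{eq:main} is at least $M\log2/(8d^2)>2\log q$. If $R\ge6p^2rsLM$, each term on the right is at most $\log q$. This proves \eqref{eq:few}.

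i) Take $r=1$, $c_1=0$, $s=k$, $W=\{k\}$, $d=D$ and $M=L+1=\lceil24D^2\log q\rceil$. The powers of an algebraic number of degree at most $D$ span a space of dimension at most $D$. So \eqref{eq:few} gives $R<6p^2k(25D^2\log q)^2$, which is within the stated bound.

ii) Put $g=rs$, $W=\{1,\dots,s\}$ and $L=\lceil24\,g!\log q\rceil$. Suppose that the numbers \eqref{eq:family} and $1$ span a space of dimension $t+1<1+g/2$. Then $t\le(g-1)/2$, and their monomials of degree at most $L$ span a space of dimension at most
\[
(L+1)^t\le d:=\big\lfloor(L+1)^{(g-1)/2}\big\rfloor.
\]
On the other hand, $M\ge(L+1)^g/g!\ge24d^2\log q$. By \eqref{eq:few}, the number of such residues is $O(LM)=O\big((\log q)^{g+1}\big)$.
\end{proof}

\section{Proof of Theorems \ref{t:3} and \ref{t:4}}\label{s:G}

Here derivatives play the part that translates played in Section~\ref{s:hur}.

\begin{Proposition}\label{p:G}
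Let $g_1,\dots,g_M$ be power series in $Py$ with bounded coefficients in $\Q_p$. Suppose that they are linearly independent over $\C_p(y)$ and that the vector $g$ satisfies a system $g'=\Omega g$ over $\Q(y)$. Let $1\le d<M$, and let $y_1,\dots,y_R\in\{0,\dots,Y-1\}$ be $R\ge1$ distinct ordinary points. Suppose that at each $y_i$ the system has size at most $S$, and the values $g_\alpha(y_i)$ span a $\Q$-vector space of dimension at most $d$. Then
\begin{equation}\label{eq:mainG}
\gamma(M,d,P)\le\log Y+\frac{2MS}{R}.
\end{equation}
\end{Proposition}

\begin{proof}
Suppose not, and choose $\eta$ strictly between the two sides. Let $\Gamma_i$ be the group generated by the $g_\alpha(y_i)$. It is not zero, because a nonzero solution does not vanish at an ordinary point. Fix a nonzero $\theta_i\in\Gamma_i$.

Take $\beta_l=y^l$ and $K=\lfloor Rn/(2M)\rfloor$, and let $n\to\infty$. Let $\Lambda$ be the integer in the definition of the size at $y_i$. For $j<n$, the linear form $\lambda(f)=\Lambda f^{(j)}(y_i)/j!$ has norm at most $1$. By Leibniz's rule,
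\[
\lambda(y^lg)=\sum_{t\le\min(j,l)}\binom lt\,y_i^{\,l-t}\,\Lambda\Omega_{j-t}(y_i)\,g(y_i).
\]
For $l<K$, each component is an integer combination of the $g_\alpha(y_i)$ with coefficients bounded by $Y^Ke^{Sn+o(n)}$. So Proposition~\ref{p:aux} applies for large $n$. It gives a nonzero row vector $A$ such that $F=A\cdot g$ satisfies $\phi_i(F^{(j)}(y_i))=0$ for all $i$ and all $j<n$.

Put $v_i=\phi_i(g(y_i))\in\Q^M$, and let $\mathbf v_i$ be the formal solution at $y_i$ with this initial value. With $\nabla$ as in the proof of Lemma~\ref{l:shid}, the vector $(\nabla^jA)(y_i)$ is rational. Hence
\[
(A\cdot\mathbf v_i)^{(j)}(y_i)=(\nabla^jA)(y_i)\cdot v_i=\phi_i\big(F^{(j)}(y_i)\big)=0\qquad(j<n).
\]
By part a) of Proposition~\ref{p:aux}, $v_i$ tends to $g(y_i)/\theta_i$, which is generic by hypothesis. By Lemma~\ref{l:open}, all the $v_i$ are generic for large $n$. Lemma~\ref{l:shid} then gives $R(n-M+1)\le Rn/2+O(1)$, which is false for large $n$.
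\end{proof}

\begin{proof}[Proof of Theorems \ref{t:3} and \ref{t:4}]
For Theorem~\ref{t:3}, add derivatives to $f_1,\dots,f_m$ to obtain a basis $f_1,\dots,f_M$ of the space spanned by all the derivatives. These are $G$-functions, they converge on the same disc, and they satisfy a first order system over $\Q(z)$. Having rational coefficients, they remain linearly independent over $\C_p(z)$. If $M=1$, the exceptional points are zeros of $f_1$ in a closed disc of convergence, so they are finite in number. We therefore assume that $M\ge2$, and we discard the finitely many poles of the system. For Theorem~\ref{t:4}, put $\nu=1$.

Put $\delta=1/(4M^3)$, choose $P$ with $Q^{1-\delta}\le P<pQ^{1-\delta}$, and put $h=p^\nu P$. We may assume that $Q$ is large, so that $h\le Q$. The multiples of $p^\nu$ in $[1,Q]$ fall into $P$ progressions
\[
a=a_0+hy,\qquad 1\le a_0\le h,\quad p^\nu\mid a_0,\quad 0\le y<Y=\lceil Q/h\rceil\le2Q^\delta.
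\]
Fix one of them. For Theorem~\ref{t:3}, put $g_\alpha(y)=f_\alpha\big((a_0+hy)/b\big)$. For Theorem~\ref{t:4}, let the $g_\alpha$ be the monomials of degree at most $L$ in the functions $\Li_k\big((a_0+c_i+hy)/b\big)$. In both cases the $g_\alpha$ are power series in $Py$ with bounded coefficients, because the original series converge on the closed disc $|z|_p\le p^{-\nu}$.

We must check that in the second case the $g_\alpha$ are linearly independent over $\C_p(y)$. The numbers $-c_i$ and $b-c_i$ are distinct, since $p\mid c_i$ and $p\nmid b$. The polynomials in $\C_p(y)[X]$ that vanish at our polylogarithms form a subspace that is stable under $\partial$ and does not contain $1$. By Lemma~\ref{l:one} this subspace is zero.

By Lemmas~\ref{l:G} and \ref{l:poly}, the system has size $O(\log Q)$ at the points of the progression. Suppose that $R\ge1$ of these points are exceptional. At each of them the $g_\alpha$ take linearly dependent values. So \eqref{eq:mainG} with $d=M-1$ gives
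\[
2\delta(1-\delta)\log Q\le\frac{\log P}{2M(M-1)^2}\le\log2+\delta\log Q+O\Big(\frac{\log Q}{R}\Big).
\]
Since $\delta\le1/32$ and $Q$ is large, this forces $R=O(1)$. Summing over the $P$ progressions gives $O(Q^{1-\delta})$ exceptional points.
\end{proof}

\section{Perspectives}\label{s:persp}

\subsection{The size of the exceptional set}
Theorem~\ref{t:2} leaves only a power of $\log q$ exceptions, while Theorem~\ref{t:1} leaves a power of $q$. The reason can be read from \eqref{eq:main}. With $P$ bounded, the left side is large only when $M$ is much larger than $d^2$. It would be interesting to have a polylogarithmic bound for full linear independence.

\subsection{Relations of unbounded degree}
A fixed rational point may escape the exceptional set in every degree that our estimates reach and still belong to it in a higher degree. For a single value, Corollary~\ref{c:2} excludes degrees up to about $q^{1/4}$. We do not know how to prove that $Z_2(a/q)$ is transcendental for almost all $a/q$.

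\subsection{The Kubota--Leopoldt values}
The value $\zeta_p(k)$ is a combination of the $Z_k(a/q)$ with a single fixed denominator $q$. A relation involving it does not produce the many exceptional points that our method needs. The irrationality of $\zeta_p(k)$ for all $p$ and all odd $k\ge3$, and even its non-vanishing, remain open.

\end{document}
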